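# Generic bounded Schrödinger operators: zero-dimensional spectrum in one dimension, and failure of generic localization in dimension four

Claude

*Autonomous unpublished manuscript*

**Abstract.** Avila and Damanik proved that a generic potential in $\ell^\infty(\mathbb Z)$ has pure point spectrum, and asked whether its essential spectrum has zero Lebesgue measure. We prove that the spectrum has Hausdorff dimension zero. More precisely, its logarithmic Hausdorff dimension is $1$, the least value possible for a bounded potential. Generic pure point spectrum follows, and both results hold on every strip. On $\mathbb Z^d$ with $d\ge4$, we show that both fail on an open set of potentials.

## 1. Results

Let $F$ be a finite connected graph, and let $\Gamma=\mathbb Z^d\times F$ be the Cartesian product graph, with adjacency operator $A$. Taking $F$ to be a point gives $\mathbb Z^d$. For real $V\in\ell^\infty(\Gamma)$, let $H_V=A+V$ on $\ell^2(\Gamma)$. A property is *generic* if it holds on a dense $G_\delta$ set for the supremum norm.

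### Previous results

For $\Gamma=\mathbb Z$, Avila and Damanik [AD, Theorems 1.1, 1.4, 1.5] proved that generically $\sigma_{\rm ess}(H_V)$ is a Cantor set of zero spectral measure. Hence $H_V$ has pure point spectrum with exponentially decaying eigenfunctions. They left open whether $\sigma_{\rm ess}(H_V)$ generically has zero Lebesgue measure [AD, Remark 1.7].

Generic zero measure was known within the class of limit-periodic potentials [Av], which is nowhere dense in $\ell^\infty(\mathbb Z)$. I know of no earlier answer to the question of [AD], and of no corresponding result on strips or in higher dimensions.

### New results

Let $\mathcal H^p_{\log}$ be the Hausdorff measure with gauge $(\log 1/t)^{-p}$, and put
$$\dim_{\log}S=\inf\{p>0:\mathcal H^p_{\log}(S)=0\}.$$
A set with $\dim_{\log}S<\infty$ has Hausdorff dimension zero.

**Theorem 1.** *Let $\Gamma=\mathbb Z$, or more generally $\Gamma=\mathbb Z\times F$. For generic $V\in\ell^\infty(\Gamma)$:*

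1. *$\dim_{\log}\sigma(H_V)=1$. In particular, $\sigma(H_V)$ has Lebesgue measure zero and Hausdorff dimension zero.*
2. *All spectral measures give zero weight to $\sigma_{\rm ess}(H_V)$, and $H_V$ has an orthonormal basis of exponentially decaying eigenfunctions.*
3. *$\sigma_{\rm ess}(H_V)$ is a Cantor set of packing dimension one.*

*Part 1 is optimal: $\mathcal H^1_{\log}(\sigma_{\rm ess}(H_V))>0$ for every bounded $V$.*

**Theorem 2.** *Let $d\ge4$. There are a nonempty open set $\mathcal U\subset\ell^\infty(\mathbb Z^d)$ and a nondegenerate interval $I$ such that $I\subset\sigma(H_V)$ for all $V\in\mathcal U$, and $H_V$ has no eigenvalue in $I$ for generic $V\in\mathcal U$. Thus pure point spectrum is not generic in $\ell^\infty(\mathbb Z^d)$.*

Both theorems rest on a dichotomy governed by the following gap-opening property of $\Gamma$:

> **(G)** $H_V$ is invertible for a dense set of $V\in\ell^\infty(\Gamma)$.

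**Theorem 3.** *Let $\Gamma=\mathbb Z^d\times F$, $d\ge1$.*

*(i) If (G) holds, then generically $\dim_{\log}\sigma(H_V)\le d$, and parts 2 and 3 of Theorem 1 hold.*

*(ii) If (G) fails, then the conclusion of Theorem 2 holds on $\Gamma$.*

Sections 3 and 4 prove Theorem 3. Section 5 proves (G) and the lower bound for $d=1$. Section 6 disproves (G) on $\mathbb Z^d$ for $d\ge4$. Whether (G) holds on $\mathbb Z^2$ and $\mathbb Z^3$ is not decided here.

The idea of Section 3 is as follows. After a small perturbation, every energy in the spectrum has a very accurate approximate eigenvector that is close to a translate of one of finitely many model vectors. These translates split into finitely many families, each with disjoint supports. The energies belonging to one family can all be moved very close to an arithmetic progression. We treat the families one at a time, on rapidly decreasing energy scales.

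## 2. Notation and standard tools

For $x,y\in\Gamma$, let $|x-y|$ be the sup-distance between their $\mathbb Z^d$-components, and let $B(x,r)=\{y:|x-y|\le r\}$. Write $[\varphi]_S=\sup_S|\varphi|$. Unmarked norms are $\ell^2$ norms for vectors and sup norms for potentials. Let $1_x$ be the indicator of the site $x$, and let $\mu_x^V$ be its spectral measure for $H_V$.

**(T1) Continuity.** The sets $\sigma(H_V)$ and $\sigma_{\rm ess}(H_V)$ are 1-Lipschitz in $V$ for the Hausdorff metric. The measure $\mu_x^V$ is weakly continuous in $V$.

**(T2) Combes–Thomas estimate** (see [AW]). If $\operatorname{dist}(z,\sigma(H_V))\ge\gamma>0$, then $|(H_V-z)^{-1}(x,y)|\le Ce^{-c|x-y|}$, where $C,c>0$ depend only on $\gamma$ and $\Gamma$. Eigenfunctions with eigenvalues outside $\sigma_{\rm ess}(H_V)$ decay exponentially.

**(T3) Bounded approximate solutions.** If $E\in\sigma(H_V)$ and $\theta>0$, there is $\varphi$ with $\|\varphi\|_\infty=1$ and $\|(H_V-E)\varphi\|_\infty\le\theta$.

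Indeed, $G=(H_V-E-is)^{-1}$ is bounded on $\ell^\infty$ by (T2) and has a symmetric kernel. Schur's test gives $\|G\|_{\infty\to\infty}\ge\|G\|_{2\to2}=1/s$. Choose $f$ with $\|f\|_\infty=1$ and $\|Gf\|_\infty\ge1/(2s)$. Then $\varphi=Gf/\|Gf\|_\infty$ works with $\theta=3s$.

**(T4) Spectral averaging** (see [AW]). If $S\subset\mathbb R$ is a Borel set of Lebesgue measure zero, then $\mu_x^{V+t1_x}(S)=0$ for almost every $t$.

**(T5) Minami's estimate** ([Mi]; see [CGK, Corollary 2.4]). Add independent random variables, uniform on $[-\rho,\rho]$, to the diagonal of a self-adjoint $n\times n$ matrix. The probability of at least two eigenvalues in an interval $J$, counted with multiplicity, is at most $C(n|J|/\rho)^2$, with $C$ absolute.

**(T6) Lovász local lemma** (see [AS]). Suppose each of finitely many events has probability at most $q$ and is independent of the family of all but at most $D$ of the others. If $eq(D+1)\le1$, then with positive probability none occurs.

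**(T7) Rank-one perturbations** ([Go], [dRMS]). Let $H$ be self-adjoint, and let $P$ be the projection onto a cyclic vector. For a dense set of $t\in\mathbb R$, the operator $H+tP$ has no eigenvalue in $\sigma_{\rm ess}(H)$.

## 3. Gap opening implies thin spectrum

**Proposition 4.** *Assume (G), and let $p>d$. For every $V_*\in\ell^\infty(\Gamma)$ and $\varepsilon\in(0,1)$ there is $V$ with $\|V-V_*\|<\varepsilon$ such that $\sigma(H_V)$ is covered by finitely many open intervals $J_i$ of length less than $\varepsilon$, with*
$$\sum_i(\log 1/|J_i|)^{-p}<\varepsilon .$$

Fix $V_*,\varepsilon,p$. Choose $\kappa\in(0,1/10)$ with $p(1-3\kappa)>d+\kappa$, and put $R=\|A\|+\|V_*\|+2$. Constants $C,c$ may depend on these data, but never on the scale $L$, which is always a sufficiently large integer. Set
$$
\rho(L)=e^{-L^{1-3\kappa}},\qquad L'=\lceil e^{L^{1-2\kappa}}\rceil,\qquad \tau(L)=e^{-L^{1-\kappa}},\qquad \delta(L)=(L')^{-d-\kappa}.
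$$
We omit the argument $L$ when it is clear. In the list $L,\ 1/\rho,\ L',\ 1/\tau$, each term eventually exceeds any fixed power of the preceding one.

**Definitions.**

- A site $x$ is *good* for $(V,E,L)$ if every function $\varphi:\Gamma\to\mathbb C$ satisfies
$$[\varphi]_{B(x,1)}\le L^{2d}\,[(H_V-E)\varphi]_{B(x,L)}+\tau\,[\varphi]_{B(x,L)}.\tag{1}$$
Otherwise it is *bad*. A *bad component* is a connected component of the set of bad sites.
- $V$ is *$L$-insulating* if, for every real $E$, all bad components have diameter at most $L$.
- $V$ is *$L$-separated* if there do not exist $E\in\mathbb R$, sites $x,y$ with $|x-y|\le L'$, and orthogonal unit vectors $f,g$ supported in $B(x,L)$ and $B(y,L)$ respectively, such that $\|(H_V-E)f\|\le\delta$ and $\|(H_V-E)g\|\le\delta$.
- An *$L$-mode* for $(V,E)$ is a unit vector $\varphi$ whose support has diameter at most $L$ and which satisfies $\|(H_V-E)\varphi\|\le L^{-4d}$.

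### 3.1. The initial scale

Property (G) is automatically uniform.

**Lemma 5.** *Assume (G). For each $\alpha>0$ there is $\gamma(\alpha)\in(0,\alpha]$ such that every $V$ with $\|V\|\le2R$ is within $\alpha$ of a potential $\tilde V$ with $\operatorname{dist}(0,\sigma(H_{\tilde V}))\ge\gamma(\alpha)$.*

*Proof.* Let $S$ be a finite $\alpha/2$-net of $[-2R,2R]$. Choose $U:\Gamma\to S$ containing a translate of every $S$-valued pattern on every finite box. By (G), there are $\tilde U$ within $\alpha/2$ of $U$ and $\gamma\in(0,\alpha]$ with $\|H_{\tilde U}f\|\ge\gamma\|f\|$ for all $f$.

Round $V$ to an $S$-valued potential. The result is a pointwise limit of translates of $U$. Along a subsequence, the same translates of $\tilde U$ converge pointwise to some $\tilde V$ within $\alpha$ of $V$. The lower bound passes to the limit for finitely supported $f$, and hence holds for all $f$. ∎

Next we juxtapose potentials whose gaps together cover all energies, an idea used in [Av].

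**Lemma 6.** *Assume (G). There is $r>0$ such that, for every large $L$, some closed ball of radius $r$ inside $\{V:\|V-V_*\|<\varepsilon\}$ consists of $L$-insulating potentials.*

*Proof.* Put $\alpha_1=\varepsilon/2$. For $1\le i\le d$, put $\gamma_i=\gamma(\alpha_i)$ and $\alpha_{i+1}=\gamma_i/8$. Let $r=\alpha_{d+1}$. Then
$$\sum_{j=1}^{d+1}\alpha_j<\varepsilon,\qquad \sum_{j=i+1}^{d+1}\alpha_j\le\gamma_i/7 .$$
Let $E_0,\dots,E_{q-1}$ be a $\gamma_d/4$-net of $[-R,R]$, and put $\ell=\lfloor L/(3q)\rfloor$.

Starting with $V^0=V_*$, define $V^1,\dots,V^d$ as follows. Lemma 5, applied to $V^{i-1}-E_s$, gives $U^{i,s}$ within $\alpha_i$ of $V^{i-1}$ with $\operatorname{dist}(E_s,\sigma(H_{U^{i,s}}))\ge\gamma_i$. On each slab $\{|x_i-3\ell j|\le\ell\}$, $j\in\mathbb Z$, set $V^i=U^{i,\,j\bmod q}$. Elsewhere set $V^i=V^{i-1}$.

Let $\|V-V^d\|\le r$ and $|E|\le R$. Choose $s$ with $|E-E_s|\le\gamma_d/4$. We claim that $x$ is good whenever $x_i\in3\ell(s+q\mathbb Z)$ for some $i$.

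Let $B=B(x,\ell)$, and let $U$ equal $V$ on $B$ and $U^{i,s}$ elsewhere. Then $\|U-U^{i,s}\|\le\gamma_i/7$, so $\operatorname{dist}(E,\sigma(H_U))\ge\gamma_d/2$. Moreover,
$$(H_U-E)(1_B\varphi)=1_B(H_V-E)\varphi+[A,1_B]\varphi .$$
The commutator term is supported at distance at least $\ell$ from $x$. So (T2) gives
$$[\varphi]_{B(x,1)}\le C[(H_V-E)\varphi]_{B(x,L)}+C\ell^de^{-c\ell}[\varphi]_{B(x,L)} .$$
This implies (1) for large $L$ and proves the claim. Hence bad components have diameter at most $3\ell q\le L$.

If $|E|>R$, the same computation with $U=V$ shows that every site is good. ∎

### 3.2. Passing to larger scales

This subsection is a deterministic multiscale analysis in the spirit of [FS]. Level spacing is used as in [EK].

**Lemma 7.** *If $\|V-V_*\|\le1$, there is $V^\sharp$ within $\rho$ of $V$ such that every potential within $\delta$ of $V^\sharp$ is $L$-separated.*

*Proof.* Let the values of $W$ be independent and uniform on $[-\rho,\rho]$. For $|x-y|\le L'$, put $\Lambda_{xy}=B(x,L)\cup B(y,L)$. Let $\mathcal E_{xy}$ be the event that the restriction of $H_{V+W}$ to $\Lambda_{xy}$ has two eigenvalues, counted with multiplicity, at distance less than $6\delta$.

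All these eigenvalues lie in $[-R,R]$. Applying (T5) to $O(1/\delta)$ overlapping intervals of length $12\delta$ gives
$$\mathbb P(\mathcal E_{xy})\le C\delta L^{2d}\rho^{-2}.$$
Each $\Lambda_{xy}$ meets $\Lambda_{x'y'}$ for at most $CL^d(L')^d$ pairs $(x',y')$. The product of these two bounds is $CL^{3d}\rho^{-2}(L')^{-\kappa}$, which tends to zero.

By (T6), any finite family of the events can be avoided. They are open subsets of the compact product space $[-\rho,\rho]^\Gamma$, so some $W$ avoids them all. Put $V^\sharp=V+W$.

Suppose that a potential within $\delta$ of $V^\sharp$ is not $L$-separated, with witnesses $E,x,y,f,g$. Then $\|(H_{V^\sharp}-E)u\|\le2\sqrt2\,\delta\|u\|$ on the span of $f$ and $g$. By min–max, the restriction of $H_{V^\sharp}$ to $\Lambda_{xy}$ has two eigenvalues in $(E-3\delta,E+3\delta)$. This is a contradiction. ∎

Suppose that $V$ is $L$-insulating, $Q$ is a bad component for $(V,E,L)$, and $x\in Q$. Every edge leaving $Q$ ends at a good site, so (1) controls $\varphi$ at both of its endpoints. The function
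$$(H_V-E)(1_Q\varphi)=1_Q(H_V-E)\varphi+[A,1_Q]\varphi$$
is supported on at most $CL^d$ sites. Consequently,
$$\|(H_V-E)(1_Q\varphi)\|\le L^{3d}\Big([(H_V-E)\varphi]_{B(x,3L)}+\tau[\varphi]_{B(x,3L)}\Big).\tag{2}$$

**Lemma 8.** *Let $V$ be $L$-insulating.*

*(a) Every $E\in\sigma(H_V)$ has an $L$-mode $\varphi$ with $\|(H_V-E)\varphi\|\le\rho$.*

*If $V$ is also $L$-separated, then:*

*(b) $V$ is $L'$-insulating.*

*(c) Every $L'$-mode for $(V,E)$ is within $1/L'$ of an $L$-mode for $(V,E)$.*

*Proof.* (a) Take $\psi$ from (T3) with $\theta=\tau$, and a site $x$ with $|\psi(x)|\ge1/2$. Then (1) fails at $x$, so $x$ lies in a bad component $Q$. By (2), the vector $\varphi=1_Q\psi/\|1_Q\psi\|$ satisfies
$$\|(H_V-E)\varphi\|\le4L^{3d}\tau\le\rho\le L^{-4d}.$$

(b) Fix $E$. Call $x$ *resonant* if some unit vector $f$ supported in $B(x,L)$ has $\|(H_V-E)f\|\le\delta$. By separation, the distance between two resonant sites is either at most $2L$ or greater than $L'$. So the resonant sites form clusters of diameter at most $2L$, at mutual distances greater than $L'$.

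If $x$ is not resonant, then every $\varphi$ satisfies
$$|\varphi(x)|\le L^{3d}\delta^{-1}[(H_V-E)\varphi]_{B(x,3L)}+\tfrac12[\varphi]_{B(x,3L)}.\tag{3}$$
For good $x$, this follows from (1). For $x$ in a bad component $Q$, nonresonance gives $\|1_Q\varphi\|\le\delta^{-1}\|(H_V-E)(1_Q\varphi)\|$. Then (3) follows from (2), since $L^{3d}\tau/\delta\le1/2$.

Now suppose that $B(x,L'/10)$ contains no resonant site. Starting anywhere in $B(x,1)$, we can iterate (3) a total of $n=\lfloor L'/(40L)\rfloor$ times. This gives
$$[\varphi]_{B(x,1)}\le2L^{3d}\delta^{-1}[(H_V-E)\varphi]_{B(x,L')}+2^{-n}[\varphi]_{B(x,L')}.$$
Since $2L^{3d}\delta^{-1}\le(L')^{2d}$ and $2^{-n}\le\tau(L')$, the site $x$ is good for $(V,E,L')$.

Thus each bad component at scale $L'$ lies within distance $L'/10$ of a single cluster. Its diameter is at most $L'/5+2L\le L'$.

(c) Let $\varphi$ be an $L'$-mode. Put $\theta=(L')^{-4d}\ge\tau$ and $b=2L^{3d}\theta/\delta$. By (1), $|\varphi|\le b$ at the sites that are good for $(V,E,L)$. By (2), every bad component $Q$ satisfies
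$$\|(H_V-E)(1_Q\varphi)\|\le2L^{3d}\theta=b\delta .$$
Since $\operatorname{supp}\varphi$ has diameter at most $L'$, separation shows that at most one component has $\|1_Q\varphi\|>b$.

Outside this exceptional component, $|\varphi|\le b$ everywhere. That part of $\varphi$ therefore has norm at most $C(L')^{d/2}b\le(L')^{-2}$. In particular, the exceptional component $Q$ exists. The vector $\varphi_1=1_Q\varphi/\|1_Q\varphi\|$ is within $2(L')^{-2}\le1/L'$ of $\varphi$, and $\|(H_V-E)\varphi_1\|\le4L^{3d}\theta\le L^{-4d}$. ∎

### 3.3. Moving energies to an arithmetic progression

For a unit vector $u$, let $Z_u(V,\theta)$ be the set of $E\in\mathbb R$ for which some unit vector $\varphi$ satisfies
$$\|\varphi-u\|\le\tfrac1{32},\qquad\|(H_V-E)\varphi\|\le\theta .$$

**Lemma 9.** *Let $\mathcal F$ be a family of unit vectors with pairwise disjoint supports. For every $V$ and all $\eta,\theta>0$, there is $\tilde V$ within $2\eta$ of $V$ such that*
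$$Z_u(\tilde V,\theta)\subset\eta\mathbb Z+[-8\theta,8\theta]\qquad\text{for all }u\in\mathcal F.\tag{4}$$

*Proof.* Suppose $E_1,E_2\in Z_u(V,\theta)$ have witnesses $\varphi_1,\varphi_2$. Self-adjointness gives $|E_1-E_2|\,|\langle\varphi_1,\varphi_2\rangle|\le2\theta$. Also $|\langle\varphi_1,\varphi_2\rangle|\ge1/2$. So, for every potential,
$$\operatorname{diam}Z_u(V,\theta)\le4\theta.\tag{5}$$

Suppose (4) holds for a pair $(U,\theta)$. We construct $W$ with $\|W\|\le8\theta$ such that (4) holds for $(U+W,\theta/2)$.

If $Z_u(U,\theta)$ is nonempty, choose $E_u$ in it and $t_u$ with $|t_u|\le8\theta$ and $E_u+t_u\in\eta\mathbb Z$. Otherwise put $t_u=0$. Let $W=t_u$ on $\operatorname{supp}u$, and $W=0$ off all these supports.

Let $E\in Z_u(U+W,\theta/2)$, with witness $\varphi$. Since $(W-t_u)u=0$,
$$\|(W-t_u)\varphi\|\le16\theta\,\|\varphi-u\|\le\theta/2 .$$
Hence $E-t_u\in Z_u(U,\theta)$. By (5), $|E-(E_u+t_u)|\le4\theta$. This is (4) for $(U+W,\theta/2)$.

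When $\theta\ge\eta/16$, (4) holds for every potential. Otherwise choose $n$ with $2^n\theta\in[\eta/16,\eta/8)$, and apply the step above $n$ times, starting from $(V,2^n\theta)$. The total perturbation is at most $16\cdot2^n\theta<2\eta$. ∎

### 3.4. Proof of Proposition 4

Take $L_0$ large, and put
$$L_{k+1}=L_k',\qquad\rho_k=\rho(L_k),\qquad\eta_k=\tfrac14L_k^{-d-\kappa}.$$
For $k\ge1$ we have $\rho_k\le\eta_k$ and $4\eta_k=\delta(L_{k-1})\le\rho_{k-1}$. We may assume that $2\rho_0\le r$, with $r$ from Lemma 6, and that $\sum_{k\ge1}1/L_k\le1/64$.

*Model vectors.* Fix a site $o$ and a finite $1/64$-net in the unit sphere of $\ell^2(B(o,L_0))$. Group the $\mathbb Z^d$-translates of its elements according to the element and the translation vector modulo $2L_0+1$. This gives finitely many families $\mathcal F_1,\dots,\mathcal F_m$, each with pairwise disjoint supports. Every $L_0$-mode is within $1/64$ of a member of some $\mathcal F_k$.

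*The potential.* Write $\mathcal B(V,s)$ for the closed ball of radius $s$ in $\ell^\infty(\Gamma)$. Let $V_0$ be the centre of the ball given by Lemma 6 at scale $L_0$. For $k=1,\dots,m$, perform two steps.

1. Apply Lemma 7 to $V_{k-1}$ at scale $L_{k-1}$, obtaining $V_{k-1}^\sharp$.
2. Apply Lemma 9 to $V^\sharp_{k-1}$ and $\mathcal F_k$, with $\eta=\eta_k$ and $\theta=3\rho_k$, obtaining $V_k$.

Then
$$\mathcal B(V_k,2\rho_k)\subset\mathcal B(V^\sharp_{k-1},4\eta_k)\subset\mathcal B(V_{k-1},2\rho_{k-1}).$$
The potential $V=V_m$ lies in all these balls. So $\|V-V_*\|<\varepsilon$, and $V$ is $L_0$-insulating and $L_k$-separated for $0\le k<m$. By Lemma 8(b), it is $L_k$-insulating for $0\le k\le m$.

*The spectrum.* Let $E\in\sigma(H_V)$. Lemma 8(a) gives an $L_m$-mode $\varphi$ with $\|(H_V-E)\varphi\|\le\rho_m$. By $m$ applications of Lemma 8(c), $\varphi$ is within $1/64$ of an $L_0$-mode. Hence it is within $1/32$ of some $u\in\mathcal F_k$.

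Since $\|V-V_k\|\le2\rho_k$, the same vector $\varphi$ shows that $E\in Z_u(V_k,3\rho_k)$. By the choice of $V_k$,
$$\sigma(H_V)\subset[-R,R]\cap\bigcup_{k=1}^m\big(\eta_k\mathbb Z+[-24\rho_k,24\rho_k]\big).$$
The $k$-th piece is covered by at most $CL_k^{d+\kappa}$ open intervals of length $50\rho_k$. For this cover,
$$\sum_i(\log1/|J_i|)^{-p}\le C\sum_{k\ge1}L_k^{\,d+\kappa-p(1-3\kappa)}.$$
The exponent is negative, and the bound does not depend on $m$. It tends to zero as $L_0\to\infty$, as do the lengths of the intervals. ∎

## 4. Proof of Theorem 3

### Part (i)

*Dimension.* Fix $p>d$ and $\varepsilon\in(0,1)$. The potentials whose spectrum has a cover as in Proposition 4 form an open set by (T1), and a dense set by that proposition. Intersecting over $p=d+1/n$ and $\varepsilon=1/j$ gives $\dim_{\log}\sigma(H_V)\le d$ generically.

*Spectral type.* As observed in [AD], (T1) implies that $V\mapsto\mu_x^V(\sigma_{\rm ess}(H_V))$ is upper semicontinuous. Its zero set is therefore a $G_\delta$.

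If $\sigma_{\rm ess}(H_V)$ has Lebesgue measure zero, then $V+t1_x$ lies in this zero set for almost every $t$. This follows from (T4), because the essential spectrum does not depend on $t$. So the zero set is dense.

Intersecting over $x$, we find that the spectral projection of $\sigma_{\rm ess}(H_V)$ vanishes generically. Exponential decay follows from (T2).

*Cantor structure and packing dimension.* Given $V$ and $r>0$, choose a sequence $(E_j,t_j)$ all of whose tails are dense in $\sigma_{\rm ess}(H_V)\times[-r,r]$. Choose unit vectors $f_j$ with disjoint finite supports and $\|(H_V-E_j)f_j\|\le1/j$. Let $W=t_j$ on $\operatorname{supp}f_j$ and $W=0$ elsewhere. Weyl's criterion and (T1) give
$$\sigma_{\rm ess}(H_{V+W})=\sigma_{\rm ess}(H_V)+[-r,r].\tag{6}$$

Let $O_n$ be the set of potentials for which there is $s\in(0,1/n)$ with the following property: within distance $1/n$ of each point of the essential spectrum, there are at least $s^{-1+1/n}$ points of the essential spectrum at mutual distances at least $s$.

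For small $s$, (6) and (T1) supply at least $c(r,n)/s$ such points for every potential within $s$ of $V+W$. Hence $V+W$ is an interior point of $O_n$, and $O_n$ has dense interior.

For $V\in\bigcap_nO_n$, every nonempty relatively open subset of $\sigma_{\rm ess}(H_V)$ has upper box dimension one. So this compact set has no isolated points and has packing dimension one [Fa, Corollary 3.9]. Generically it also has measure zero, and is then a Cantor set.

### Part (ii)

If (G) fails, there is an open ball of some radius $3\varepsilon$ on which $0\in\sigma(H_V)$. Let $\mathcal U$ be the concentric open ball of radius $\varepsilon$, and let $I=[-\varepsilon,\varepsilon]$. Adding constants to $V$ shows that $I\subset\sigma(H_V)$ for all $V\in\mathcal U$.

*Claim: for generic $V\in\mathcal U$, we have $I\subset\operatorname{supp}\mu_x^V$ for all $x$.*

Fix $x$ and an open interval $J\subset I$ with rational endpoints. The condition $\mu_x^V(J)>0$ is open, so it suffices to prove that it is dense in $\mathcal U$. Suppose instead that it fails throughout a neighbourhood of some $V\in\mathcal U$.

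Choose $y$ with $\mu_y^V(J)>0$, and let $G_t$ be the Green function of $H_{V+t1_y}$. For small $t$, the function $G_t(x,y;\cdot)$ is analytic on $(\mathbb C\setminus\mathbb R)\cup J$. It is not identically zero, because its leading coefficient at infinity counts, up to sign, the shortest paths from $x$ to $y$. The resolvent identity reads
$$G_0(x,y;z)=\big(1+tG_0(y,y;z)\big)\,G_t(x,y;z).$$
So $G_0(y,y;\cdot)$ is meromorphic on the same domain. Since $\mu_y^V(J)>0$, it has a pole $E\in J$.

For each small $t\ne0$, it therefore takes the value $-1/t$ at a point $z_t\neq E$, with $z_t\to E$ as $t\to0$. Then $G_0(x,y;z_t)=0$, which contradicts the identity theorem. This proves the claim.

Now consider the set of $V\in\mathcal U$ for which $\mu_x^V$ has no atom of mass at least $1/n$ in $I$. It is open, by weak continuity and compactness of $I$. It is dense, by the claim and (T7) applied on the cyclic subspace of $1_x$. Intersecting over $x$ and $n$ shows that a generic $V\in\mathcal U$ has no eigenvalue in $I$. ∎

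## 5. Dimension one: proof of Theorem 1

Let $\Gamma=\mathbb Z\times F$ and $w=|F|$. By Theorem 3(i), it remains to prove (G) and the lower bound.

### 5.1. Control of transfer matrices

Let $A_F$ be the adjacency matrix of $F$. The potential on one slice is a diagonal $w\times w$ matrix $D$. The corresponding transfer matrix at energy zero is
$$T(D)=\begin{pmatrix}-A_F-D&-I\\ I&0\end{pmatrix}=\begin{pmatrix}I&-D\\0&I\end{pmatrix}T\in \mathrm{Sp}(2w,\mathbb R),\qquad T=T(0).$$
The next lemma is a variant of the Zariski density computation in [GM]. Submersions are used for a similar purpose in [AD].

**Lemma 10.** *For some $k$, the map $\Phi(D_1,\dots,D_k)=T(D_k)\cdots T(D_1)$ into $\mathrm{Sp}(2w,\mathbb R)$ is a submersion at a dense set of points.*

*Proof.* Let $\omega$ be the symplectic form. Identify $\mathrm{Sym}^2(\mathbb R^{2w})$ with $\mathfrak{sp}(2w,\mathbb R)$ by letting $ab$ act as $z\mapsto\omega(a,z)b+\omega(b,z)a$. Then
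$$[v^2,ab]=2\omega(v,a)\,vb+2\omega(v,b)\,va .$$
Suppose a Lie subalgebra contains $v^2$ and $\mathrm{Sym}^2S$, where $S$ is a subspace with $\omega(v,a)\ne0$ for some $a\in S$. Taking first $b=a$ and then arbitrary $b\in S$, we see that it contains $\mathrm{Sym}^2(S+\mathbb Rv)$.

Put $p_i=(e_i,0)$. Then $T^{-1}p_i=(0,-e_i)$ and $Tp_i=(-A_Fe_i,e_i)$. These $3w$ vectors span $\mathbb R^{2w}$. The form $\omega$ pairs $p_i$ nontrivially with $T^{\pm1}p_i$. It pairs $Tp_i$ nontrivially with $T^{-1}p_j$ when $i,j$ are adjacent in $F$. Since $F$ is connected, we can add the vectors one at a time and conclude that their squares generate $\mathfrak{sp}(2w,\mathbb R)$.

Let $U_0=\{T(D)T^{-1}:D\text{ diagonal}\}$ and $U_j=T^jU_0T^{-j}$. The Lie algebra of $U_j$ is spanned by the $(T^jp_i)^2$. So any three consecutive groups $U_j$ generate $\mathrm{Sp}(2w,\mathbb R)$.

Let $Y_k$ be the Zariski closure of $U_0\cdots U_{k-1}$ in $\mathrm{Sp}(2w,\mathbb C)$. These irreducible varieties increase with $k$, so they equal a fixed $Y$ for all large $k$. Then $YU_j\subset Y$ for all large $j$. As $Y$ contains the identity, it contains $\mathrm{Sp}(2w,\mathbb R)$, and so $Y=\mathrm{Sp}(2w,\mathbb C)$.

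The image of $\Phi$ is $U_0\cdots U_{k-1}T^k$. For large $k$, the polynomial map $\Phi$ is therefore dominant, and its differential has full rank off a proper algebraic subset. ∎

### 5.2. Proof of (G)

We use a symplectic version of Millionshchikov's method of rotations. Fix $V$ and $\varepsilon>0$.

*Step 1: available perturbations.* Choose finitely many submersion points of $\Phi$ that are $\varepsilon/2$-dense in $[-\|V\|,\|V\|]^{wk}$. Cut $\mathbb Z$ into blocks of length $k$, and replace $V$ on each block by one of these points within distance $\varepsilon/2$. Let $M_n$, $n\in\mathbb Z$, be the resulting block transfer matrices.

Submersions are open and only finitely many points are used. Hence there is a neighbourhood $\mathcal N$ of the identity in $\mathrm{Sp}(2w,\mathbb R)$ such that every sequence $(M_ng_n)$ with $g_n\in\mathcal N$ comes from a potential within $\varepsilon$ of $V$.

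Let $\mathsf J$ be the standard complex structure on $\mathbb R^{2w}$. For a Lagrangian subspace $\mathcal L$, let $S_{\mathcal L}$ be the symplectic map equal to $e^s$ on $\mathcal L$ and $e^{-s}$ on $\mathsf J\mathcal L=\mathcal L^\perp$. Fix $s>0$ so small that $S_{\mathcal L}e^{t\mathsf J}\in\mathcal N$ for all $\mathcal L$ and all $|t|\le s$.

*Step 2: a small rotation prevents contraction.* We claim there is $c>0$ such that, for every symplectic $P$ and every Lagrangian $\mathcal L$, some $|t|\le s$ satisfies
$$\|Pe^{t\mathsf J}v\|\ge c\|v\|\qquad\text{for all }v\in\mathcal L.\tag{7}$$
The symplectic singular value decomposition gives a $P^*P$-invariant Lagrangian $\mathcal L^+$ on which $P^*P\ge1$. So $\|Pv\|$ is at least the norm of the orthogonal projection of $v$ to $\mathcal L^+$.

Choose unitary coordinates $\mathbb R^{2w}=\mathbb C^w$ in which $\mathcal L^+=\mathbb R^w$ and $\mathcal L=u\mathbb R^w$, with $u$ unitary. The projection of $e^{t\mathsf J}\mathcal L$ to $\mathcal L^+$ has matrix $\operatorname{Re}(e^{it}u)$. Its determinant is a trigonometric polynomial in $t$ with leading coefficient $2^{-w}\det u\neq0$. So the maximum over $|t|\le s$ of its least singular value is a positive continuous function of $u$. Compactness of the unitary group proves (7).

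*Step 3: an expanding family.* Choose $N$ with $ce^{sN}\ge2$, and group the blocks $N$ at a time. Consider one group $M_1,\dots,M_N$, with product $P=M_N\cdots M_1$, and any Lagrangian $\mathcal L$. Choose $t$ by (7). Put $\mathcal K_1=e^{t\mathsf J}\mathcal L$ and $\mathcal K_{n+1}=M_n\mathcal K_n$. The perturbed product
$$Q=M_NS_{\mathcal K_N}\cdots M_1S_{\mathcal K_1}e^{t\mathsf J}$$
is allowed by Step 1. It equals $e^{sN}Pe^{t\mathsf J}$ on $\mathcal L$, so it expands every vector of $\mathcal L$ by a factor of at least $2$. Continue in the next group with the Lagrangian $Q\mathcal L$.

Start this procedure at group $-n$, and take a pointwise subsequential limit as $n\to\infty$. We obtain $\tilde V$ within $\varepsilon$ of $V$, with uniformly bounded group transfer matrices $Q_j$, and Lagrangians $\mathcal L_j$, $j\in\mathbb Z$, such that
$$Q_j\mathcal L_j=\mathcal L_{j+1},\qquad\|Q_jv\|\ge2\|v\|\quad(v\in\mathcal L_j).$$

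*Step 4: invertibility.* In orthonormal symplectic bases adapted to $\mathcal L_j\oplus\mathsf J\mathcal L_j$,
$$Q_j=\begin{pmatrix}X_j&*\\0&(X_j^{\mathsf T})^{-1}\end{pmatrix},\qquad\|X_j^{-1}\|\le\tfrac12 .$$
Let $\varphi$ be bounded, and put $\theta=\|H_{\tilde V}\varphi\|_\infty$. Write its Cauchy data at the start of group $j$ as $z_j=(a_j,b_j)$ in these bases. Then $\|z_{j+1}-Q_jz_j\|\le C\theta$, so
$$\|b_{j+1}\|\le\tfrac12\|b_j\|+C\theta,\qquad\|a_j\|\le\tfrac12\|a_{j+1}\|+C\|b_j\|+C\theta .$$
Taking suprema over $j$ gives $\|\varphi\|_\infty\le C\theta$. By (T3), $0\notin\sigma(H_{\tilde V})$. This proves (G).

### 5.3. The lower bound

This is the log-Hölder continuity argument of Craig and Simon [CS], in deterministic form.

Let $V$ be any bounded potential, and let $H_n$ be the restriction of $H_V$ to $\{1,\dots,n\}\times F$. Let $\nu$ be a weak limit point of the normalized eigenvalue counting measures of $H_n$. Decoupling this box changes $H_V$ by an operator of rank at most $4w$. So $H_n$ has boundedly many eigenvalues in any fixed compact interval disjoint from $\sigma_{\rm ess}(H_V)$. Hence $\nu$ is a probability measure on $\sigma_{\rm ess}(H_V)$.

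For nonreal $z$, consider the $w\times w$ block of $(H_n-z)^{-1}$ between the first and last slices. By Jacobi's complementary minor formula, its determinant is $\pm1/\det(H_n-z)$. Indeed, the complementary submatrix of $H_n-z$ is block triangular with identity diagonal blocks. Thus $|\det(H_n-z)|\ge|\operatorname{Im}z|^w$, and in the limit
$$\int\log|t-z|\,d\nu(t)\ge0 .$$
Take $z=E+ir$, with $E\in\sigma_{\rm ess}(H_V)$ and $0<r<1/4$. The integrand is at most $\log 2r$ on $[E-r,E+r]$, and at most $C$ on the rest of the support. Therefore
$$\nu([E-r,E+r])\le \frac{C}{\log(1/r)}.$$
The mass distribution principle gives $\mathcal H^1_{\log}(\sigma_{\rm ess}(H_V))>0$. Theorem 1 is proved. ∎

## 6. Dimension at least four: proof of Theorem 2

By Theorem 3(ii), it suffices to disprove (G). The obstruction is the absence of a gap at an interface between distinct topological phases; see [PS]. A related obstruction for complex band operators on $\mathbb Z^2$ appears in [LW, Theorem 3.1]. We need a real example, and we must then realize it using only a scalar potential.

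Let $X$ be a subset of $\mathbb Z^d$, or $X=\mathbb Z^4\times\{1,\dots,n\}$. A *band operator* on $\ell^2(X)$ is a bounded operator whose matrix entries vanish beyond a fixed distance from the diagonal. Let $\mathfrak B(X)$ be the norm closure of the band operators. It is a unital $C^*$-algebra.

Call a self-adjoint $h\in\mathfrak B(X)$ *stably singular* if all sufficiently close self-adjoint elements of $\mathfrak B(X)$ are noninvertible. This is an open condition. We will construct a stably singular $H_V$.

### 6.1. A real stably singular operator

**Lemma 11.** *There is a stably singular real symmetric operator $h$ on $\ell^2(\mathbb Z^4\times\{1,\dots,8\})$ whose entries take finitely many values, and which couples $(x,i)$ to $(y,j)$ only if $x$ and $y$ are equal or adjacent.*

*Proof.* For a continuous function $f$ on $S^3$, let $\hat f$ denote multiplication by $f(x/\|x\|_2)$ on $\mathbb Z^4$, with an arbitrary value at $x=0$. For scalar $f$, it commutes with $\mathfrak B$ modulo compact operators.

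Let $k\in\mathfrak B(\mathbb Z^4\times\{1,\dots,n\})$ be self-adjoint and invertible, and let $f:S^3\to SU(2)$ be continuous. On $\ell^2(\mathbb Z^4;\mathbb C^n)\otimes\mathbb C^2$, put
$$P_k=1_{(-\infty,0)}(k)\otimes1,\qquad U(k,f)=1+P_k(\hat f-1).$$
The operator $U(k,f)$ is unitary modulo compact operators. For fixed $k$, its Fredholm index $\operatorname{ind}(k,f)$ depends only on the homotopy class of $f$.

Let $\gamma_0,\dots,\gamma_4$ be anticommuting self-adjoint unitary $4\times4$ matrices. Let $k_0$ be the invertible, translation-invariant operator with symbol
$$\sum_{j=1}^4\gamma_j\sin\xi_j+\gamma_0\Big(\sum_{j=1}^4\cos\xi_j-3\Big).$$
Let $f_0:S^3\to SU(2)$ be the standard identification. We use two published facts.

- The negative spectral bundle of $k_0$ has second Chern number $\pm1$ [PS, §2.2.4].
- For an invertible, self-adjoint, translation-invariant band operator $k$ on $\mathbb Z^4$, this Chern number equals, up to sign, the index of $P_k\hat f_0P_k$ on the range of $P_k$ [PLB, Theorem 2].

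Thus $\operatorname{ind}(k_0,f_0)=\pm1$.

Let a bar denote entrywise complex conjugation. Conjugation preserves Fredholm indices, and $\bar f_0=\sigma_2f_0\sigma_2$, where $\sigma_2$ is the second Pauli matrix. So
$$\operatorname{ind}(\bar k_0,f_0)=\operatorname{ind}(k_0,\bar f_0)=\operatorname{ind}(k_0,f_0).$$
Taking real and imaginary parts entrywise, define the real symmetric operator
$$k_+=\begin{pmatrix}\operatorname{Re}k_0&-\operatorname{Im}k_0\\ \operatorname{Im}k_0&\operatorname{Re}k_0\end{pmatrix}.$$
It is conjugate to $k_0\oplus\bar k_0$ by a constant unitary. Hence $\operatorname{ind}(k_+,f_0)=\pm2$. The operator $k_-=1$ has index zero. With $\chi=1_{\{x_1>0\}}$, define
$$h=\chi k_+\chi+(1-\chi).$$

Suppose $h'\in\mathfrak B$ is self-adjoint and invertible, with $\|h'-h\|<\varepsilon$. We show that, for $\varepsilon$ small depending only on $k_\pm$, the index $\operatorname{ind}(h',f_0)$ equals both $\operatorname{ind}(k_+,f_0)$ and $\operatorname{ind}(k_-,f_0)$. This contradiction will prove the lemma.

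Choose $f$ homotopic to $f_0$ with $f=1$ on the hemisphere $\{\zeta_1\le0\}$. Let $\mathfrak C$ be the $C^*$-subalgebra of the Calkin algebra generated by $\mathfrak B\otimes M_2(\mathbb C)$ and the scalar operators $\hat g$, $g\in C(S^3)$. The latter are central. So for each irreducible representation $\pi$ of $\mathfrak C$ there is $\zeta\in S^3$ with $\pi(\hat g)=g(\zeta)$ for all $g$.

If $\zeta_1\le0$, then $\pi(U(h',f))=1=\pi(U(k_+,f))$.

If $\zeta_1>0$, choose $g$ with $g(\zeta)=1$ and compact support in the open hemisphere containing $\zeta$. Then $(h-k_+)\hat g$ has finite rank, so $\pi(h)=\pi(k_+)$. Hence $\|\pi(h')-\pi(k_+)\|<\varepsilon$. The spectrum of $\pi(k_+)$ lies in that of $k_+$. The Riesz projection formula therefore gives $\|\pi(P_{h'})-\pi(P_{k_+})\|\le1/2$ for small $\varepsilon$, uniformly in $\pi$.

It follows that the unitaries $U(h',f)$ and $U(k_+,f)$ are at distance at most $1<2$ in the Calkin algebra. So they have the same index. The argument for $k_-$ is identical, with the hemispheres exchanged. ∎

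### 6.2. Realization by a potential

We use the following observation three times.

**Elimination.** Partition $X=X_1\sqcup X_2$, and write a self-adjoint $H\in\mathfrak B(X)$ as $\begin{pmatrix}H_{11}&H_{12}\\H_{21}&H_{22}\end{pmatrix}$. If $H_{22}$ is invertible and the Schur complement $H_{11}-H_{12}H_{22}^{-1}H_{21}$ is stably singular, then so is $H$. Indeed, near $H$ the Schur complement is a continuous function with values in $\mathfrak B(X_1)$, and it is invertible exactly when the full operator is.

*Step 1: the graph.* We represent each index $(x,i)$ of $h$ by a path in $\mathbb Z^4$, called its *bus*. We represent each nonzero off-diagonal coupling by a path joining two buses, called a *wire*.

Each coupling joins $(x,i)$ to $(x+z,j)$, where either $z\in\{e_1,\dots,e_4\}$, or $z=0$ and $i<j$. Call $(i,j,z)$ its *type*. Give each type two integers $a>b>8$, with all these integers distinct, and let $K$ exceed them all. The bus of $(x,i)$ is the segment
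$$Kx+\{(t,i,0,0):0\le t<K\}.$$
For each type, consider the lattice path in $(\mathbb Z/K\mathbb Z)^4$ with successive corners
$$\begin{gathered}(a,i,0,0),\ (a,i,a,0),\ (a,i,a,a),\ (a,a,a,a),\ (b,a,a,a),\ (b,b,a,a),\\ (b,b,b,a),\ (b,b,b,b),\ (b,j,b,b),\ (b,j,b,0),\ (b,j,0,0).\end{gathered}$$
Each side follows a coordinate circle without crossing between $K-1$ and $0$. There is one exception: if $z=e_\nu$, the side changing coordinate $\nu$ from $a$ to $b$ goes the other way round.

This path is simple, because nonconsecutive sides lie on disjoint circles. It meets the projected buses only at its endpoints. Each of its points has either at least three coordinates in $\{a,b\}$, or first coordinate in $\{a,b\}$ and second coordinate in $\{1,\dots,8\}$. So paths of different types are disjoint.

The lift starting at $Kx+(a,i,0,0)$ ends at $K(x+z)+(b,j,0,0)$. Use it as the wire for the corresponding coupling whenever that coupling is nonzero.

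Dilate this graph of buses and wires by $4$, subdividing each edge into four lattice edges. The result is an *induced* subgraph of $\mathbb Z^4$. Call its vertex set $X$ and its adjacency operator $A_X$. Each bus is now a path $v_0,\dots,v_{4(K-1)}$, and wires attach only at vertices whose index is divisible by $4$.

*Step 2: eliminating the wires.* Consider the wire for an entry $h_{\alpha\beta}\ne0$. It has $r\ge3$ interior vertices. Let $C$ be the Schrödinger matrix on these vertices. If $C$ is invertible, eliminating them creates the coupling $(-1)^r/\det C$ between the two endpoints, together with diagonal terms at those endpoints.

Give the first $r-1$ interior vertices the potential $3$. Then $\det C$ is a nonconstant affine function of the last value. Choose that value so that $(-1)^r/\det C=h_{\alpha\beta}$.

Choose the potential at the endpoints to cancel the new diagonal terms. Put $h_{\alpha\alpha}$ at the vertex $v_0$ of bus $\alpha$, and zero at all remaining bus vertices. Only finitely many matrices $C$ occur. So this potential $V_X$ is bounded, and the eliminated block is invertible.

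The Schur complement $H_1$ of $A_X+V_X$ consists of the adjacency operators of the buses, the entries $h_{\alpha\alpha}$ at their initial vertices, and the couplings $h_{\alpha\beta}$ between attachment vertices.

*Step 3: eliminating the buses.* Now eliminate all bus vertices except the initial ones. Listing odd-indexed vertices first, the eliminated block has the form
$$\begin{pmatrix}0&Y\\Y^*&Z\end{pmatrix}.$$
Here $Y$ is a direct sum of identical finite triangular matrices with unit diagonal. So the block is invertible.

Let $\xi$ be a vector on the initial vertices. The quadratic form of the Schur complement at $\xi$ is $\langle\psi,H_1\psi\rangle$, where $\psi$ extends $\xi$ and $H_1\psi=0$ at the eliminated vertices. The equations at odd vertices force $\psi(v_{2j})=(-1)^j\xi_\alpha$ on bus $\alpha$. So the bus edges contribute zero to the form, and $\psi=\xi_\alpha$ at every attachment vertex of that bus. Hence
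$$\langle\psi,H_1\psi\rangle=\langle\xi,h\xi\rangle ,$$
and the Schur complement is $h$.

The identification of $(x,i)$ with the initial vertex $4(Kx+(0,i,0,0))$ preserves the class of band operators in both directions. By Lemma 11 and elimination, $A_X+V_X$ is stably singular.

*Step 4: the full lattice.* Regard $X$ as a subset of $\mathbb Z^4\times\{0\}\subset\mathbb Z^d$. Put $V=V_X$ on $X$ and $V=M$ elsewhere. For $M>2d$, the block of $H_V$ on $\mathbb Z^d\setminus X$ is invertible. Since $X$ is induced, the Schur complement on $X$ differs from $A_X+V_X$ by at most $(2d)^2/(M-2d)$ in norm.

For a sufficiently large finite $M$, this Schur complement is stably singular, and so is $H_V$. Thus (G) fails on $\mathbb Z^d$, and Theorem 2 follows from Theorem 3(ii). ∎
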